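# The error term in a mean value of central Rankin–Selberg $L$-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a Hecke–Maass cusp form $f$ for $SL(3,\mathbb Z)$. X. Li evaluated the average of $L(\frac12,f\times u_j)L(\frac12,u_j)$ over the even Maass forms $u_j$ for $SL(2,\mathbb Z)$ with an error $O(T^{11/6+\varepsilon})$. We lower the exponent to $14/9$, and to $17/13$ if the Lindelöf hypothesis holds for $\zeta(s)$. The main tool is a large value estimate for $L(\frac12+it,f)$.

## 1. Introduction

A spectral average of central $L$-values is usually computed together with its continuous analogue, which must then be removed. For $L$-functions of high degree this can be the hardest step. In this paper we study it for a product of degree eight.

Let $f$ be a fixed Hecke–Maass cusp form for $SL(3,\mathbb Z)$, with dual $\tilde f$ and Fourier coefficients $A(m,n)$, where $A(1,1)=1$. Let
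$$u_j(z)=2\sum_{n\ne0}\rho_j(n)\sqrt{|n|y}\,K_{it_j}(2\pi|n|y)e(nx)$$
run over an orthonormal basis of Hecke–Maass cusp forms for $SL(2,\mathbb Z)$, with Hecke eigenvalues $\lambda_j(n)$. Put $\omega_j=4\pi|\rho_j(1)|^2/\cosh\pi t_j$ and
$$L(s,u_j)=\sum_n\frac{\lambda_j(n)}{n^s},\qquad L(s,f)=\sum_n\frac{A(1,n)}{n^s},\qquad L(s,f\times u_j)=\sum_{m,n}\frac{A(m,n)\lambda_j(n)}{(m^2n)^s}.$$
Define $E_f(T)$ by
$${\sum_j}'\omega_je^{-t_j^2/T^2}L(\tfrac12,f\times u_j)L(\tfrac12,u_j)=\frac{12}{\pi^3}L(1,f)L(1,\tilde f)T^2+E_f(T),$$
where the prime restricts the sum to even forms. Li [Li, Theorem 1.1] proved that $E_f(T)\ll T^{11/6+\varepsilon}$. (She absorbs $\omega_j$ into the $L$-functions.) We prove the following.

**Theorem 1.1.** *For every $\varepsilon>0$,*
$$E_f(T)\ll_{f,\varepsilon}T^{14/9+\varepsilon}.$$
*If $\zeta(\frac12+it)\ll(1+|t|)^{\mu+\varepsilon}$, then also $E_f(T)\ll T^{17/13+2\mu+\varepsilon}$.*

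This is a consequence of the next two theorems.

**Theorem 1.2.** *We have*
$$E_f(T)=-\int_{-\infty}^\infty e^{-t^2/T^2}\frac{L(\frac12+it,f)L(\frac12-it,f)|\zeta(\frac12+it)|^2}{|\zeta(1+2it)|^2}\,dt+O(T^{1+\varepsilon}).$$

**Theorem 1.3.** *With $\mu$ as above and $\kappa=\min(\frac{14}9,\frac{17}{13}+2\mu)$,*
$$\int_0^T|L(\tfrac12+it,f)\zeta(\tfrac12+it)|^2dt\ll T^{\kappa+\varepsilon}.\tag{1.1}$$

When $f$ is self-dual, the integrand in Theorem 1.2 is nonnegative. Since $\zeta(1+2it)^{\pm1}\ll|t|^\varepsilon$ for $|t|\ge1$, we obtain

**Corollary 1.1.** *Let $f$ be self-dual and $\kappa\ge1$. Then $E_f(T)\ll T^{\kappa+\varepsilon}$ for all $\varepsilon>0$ if and only if (1.1) holds with this $\kappa$.*

**Remarks.** 1. One expects the exponent $1$ in Theorem 1.1. We reach it only with the continuous spectrum included. By the corollary, the expected bound requires a sharp mean square estimate for an $L$-function of degree four, the analogue of the eighth moment of $\zeta$.

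2. We know of no stated improvement of Li's exponent. The mechanism behind Theorem 1.2 is the known $GL(4)\times GL(2)$ spectral reciprocity; see [BLM], [BK] and, for this very moment, Humphries and Khan [HK]. We give a short direct proof.

Dasgupta, Leung and Young [DLY], building on [ALM], showed that $\int_0^T|L(\frac12+it,f)|^2dt\ll T^{4/3+\varepsilon}$. This gives (1.1) with $\kappa=\frac43+2\mu$, which is $23/14=1.642\ldots$ with Bourgain's $\mu=13/84$ [Bo]. For symmetric square lifts, adding [HB] and [BJN] gives $34/21=1.619\ldots$. Our exponent is $14/9=1.555\ldots$.

3. A proof of the Riemann hypothesis has been announced by Alpöge (see [Pa, §6]). We have not seen it and do not use it. It would give $\mu=0$, and so the exponent $17/13$ in Theorem 1.1, against $4/3$ from [DLY].

For Theorem 1.3 we bound the mean square of $L(\frac12+it,f)$ on the sparse sets where $\zeta$ is large. We express it through a Fourier–Jacobi coefficient of a vector that is almost invariant under a large box in $SL(3,\mathbb R)$. Cauchy's inequality then reduces the problem to counting integer matrices. The use of almost invariant and localized vectors to bound periods goes back to [Ve] and [NV], among others.

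## 2. A review of automorphic forms

Implied constants may depend on $f$ and $\varepsilon$. An error is *negligible* if it is $O(T^{-B})$ for every $B$.

Let $\epsilon_j=\pm1$ be the parity of $u_j$. Put $\lambda_j(-l)=\epsilon_j\lambda_j(l)$, $\eta_t(n)=\sum_{ad=n}(a/d)^{it}$, and
$$\Delta^\pm(n,l;h)=\sum_j\omega_jh(t_j)\lambda_j(n)\lambda_j(\pm l)+\int_{-\infty}^\infty h(t)\frac{\eta_t(n)\eta_t(l)}{|\zeta(1+2it)|^2}dt,$$
where both parities occur. For $h$ even, entire and rapidly decreasing in horizontal strips, Kuznetsov's formula is
$$\Delta^\pm(n,l;h)=\frac{\mathbf 1_{n=\pm l}}\pi\int h(t)\tanh(\pi t)t\,dt+\sum_{c\ge1}\frac{S(n,\pm l;c)}cH^\pm\Big(\frac{2\sqrt{nl}}c\Big),$$
$$H^+(x)=2i\int J_{2it}(2\pi x)\frac{h(t)t}{\cosh\pi t}dt,\qquad H^-(x)=\frac4\pi\int K_{2it}(2\pi x)\sinh(\pi t)h(t)t\,dt.$$
Call $h$ a *weight of size $T$* if it is even, smooth, supported in $T\le|t|\le4T$, and $h^{(i)}\ll_iT^{-i}$.

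**Lemma 2.1.** *Let $h$ be a weight of size $T$ and $\delta>0$. Up to negligible errors,*
$$\Delta^+(n,l;h)=\frac{\mathbf 1_{n=l}}\pi\int h(t)|t|\,dt\qquad(nl\le T^{4-\delta}),$$
$$\Delta^-(n,l;h)=T\sum_c\frac{S(n,-l;c)}c\,h^*\Big(\frac{\sqrt{nl}}{cT}\Big)\qquad(nl\le T^5).$$
*Here $h^*$ depends linearly on $h$, has bounded derivatives, and is supported in a fixed compact subset of $(0,\infty)$.*

**Proof.** Convolve $h$ with a fixed even function whose Fourier transform lies in $C_c^\infty$ and equals $1$ near $0$. This changes $h$ and its derivatives by $O(T^{-B}(1+|t|)^{-B})$, and makes Kuznetsov's formula applicable. A contour shift gives $H^\pm(x)\ll T^2x^{3/4}$ for $x\le1$, so by Weil's bound we may truncate $c$ at a power of $T$.

The usual integral representations of the Bessel functions give
$$H^+(x)=\frac2\pi\int\cos(2\pi x\cosh\xi)k(\xi)d\xi,\qquad H^-(x)=\frac2\pi\int\cos(2\pi x\sinh\xi)k(\xi)d\xi,$$
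where $k(\xi)=\int h_1(t)\cos(2t\xi)dt$ and $h_1(t)=h(t)t\tanh\pi t$. We may now return to the original $h$ and restrict smoothly to $|\xi|\le T^{-1+\varepsilon}$.

In $H^+$ we have $x\ll T^{2-\delta/2}$. The phase $2\pi x\cosh\xi\pm2t\xi$ then has derivative of size $T$, so the integral is negligible.

In $H^-$, expand $e(x(\sinh\xi-\xi))$ in a Taylor series. By Fourier inversion, $H^-(x)$ is, up to a negligible error, a finite linear combination of the functions $x^ah_1^{(b)}(\pi x)$ with $b\ge3a$. $\Box$

As $SL(2,\mathbb Z)$ has no exceptional eigenvalue, we also have [DI, Theorem 9]
$$\sum_kS(r,\pm n;k)\psi(k/x)\ll x^{1+\varepsilon}(rn)^{1/2+\varepsilon}\qquad(r,n,x\ge1),\tag{2.1}$$
uniformly for $\psi$ in a bounded subset of $C_c^\infty(0,\infty)$.

On $GL(3)$ we use the bound $\sum_{m^2n\le x}|A(m,n)|^2\ll x$, Bump's identity [Bu]
$$\sum_{m,n}\frac{A(m,n)}{m^{s_1}n^{s_2}}=\frac{L(s_1,\tilde f)L(s_2,f)}{\zeta(s_1+s_2)},\tag{2.2}$$
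and the Voronoi formula [MS]. For $(d,c)=1$ and $\psi$ as above, the latter reads
$$\sum_nA(m,n)e\Big(\frac{n\bar d}c\Big)\psi\Big(\frac{m^2n}N\Big)=c\sum_\pm\sum_{n_1|mc}\sum_{n_2\ge1}\frac{A(n_2,n_1)}{n_1n_2}S\Big(md,\pm n_2;\frac{mc}{n_1}\Big)\Psi^\pm\Big(\frac{Nn_1^2n_2}{(mc)^3}\Big),\tag{2.3}$$
where $(x\partial_x)^i\Psi^\pm(x)\ll(1+x)^{-B}$.

Finally, let $G=SL(3,\mathbb R)\cong PGL(3,\mathbb R)$ and $\Gamma=SL(3,\mathbb Z)$. Let $U$ be the group of matrices
$$u(\alpha,\beta,z)=\begin{pmatrix}1&\alpha&z\\&1&\beta\\&&1\end{pmatrix}.$$
Each smooth vector $\phi$ in the representation generated by $f$ has an expansion
$$\phi(g)=\sum_{\gamma\in U_2(\mathbb Z)\backslash SL(2,\mathbb Z)}\sum_{m\ge1}\sum_{n\ne0}\frac{A(m,n)}{m|n|}W\Big(\mathrm{diag}(mn,m,1)\begin{pmatrix}\gamma&\\&1\end{pmatrix}g\Big).\tag{2.4}$$
Here $U_2$ is the upper unipotent subgroup of $GL(2)$, and $W(u(\alpha,\beta,z)g)=e(\alpha+\beta)W(g)$.

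We need two facts about the restriction of $W$ to $GL(2,\mathbb R)$, the Kirillov model (see [JS], [Ba], [Ja, Proposition 5]). First, every smooth function with this transformation law under $U_2$ and with compact support modulo $U_2$ is such a restriction. Second,
$$\|\phi\|^2_{L^2(\Gamma\backslash G)}=c_f\int_{U_2\backslash GL(2,\mathbb R)}|W|^2.\tag{2.5}$$

## 3. $L$-functions

Write $\mathcal L_j=L(\frac12,f\times u_j)L(\frac12,u_j)$, which is zero for odd $u_j$, and
$$\mathcal L(t)=L(\tfrac12+it,f)L(\tfrac12-it,f)|\zeta(\tfrac12+it)|^2.$$
For even $u_j$ the approximate functional equation (cf. [Li, Lemma 3.3]) is $L(\frac12,f\times u_j)=R_j$, where
$$R_j=\sum_{m,n}\frac{\lambda_j(n)}{m\sqrt n}\big(A(m,n)V_1(m^2n,t_j)+A(n,m)V_2(m^2n,t_j)\big),$$
$$V_k(y,t)=\frac1{2\pi i}\int_{(2)}y^{-s}e^{s^2}\frac{\gamma_k(\frac12+s,t)}{\gamma_1(\frac12,t)}\frac{ds}s.$$
Here $\gamma_1,\gamma_2$ are the gamma factors of $f\times u_j$ and $\tilde f\times u_j$ in the even case. We define $R_j$ by the same formula for odd $u_j$.

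For either parity, the functional equation of $L(s,u_j)$ is
$$L(\tfrac12-s,u_j)=\gamma_0(s,t_j)\Big(\epsilon_j-\frac{\sin\pi s}{\cosh\pi t_j}\Big)L(\tfrac12+s,u_j),$$
$$\gamma_0(s,t)=\pi^{-1}(2\pi)^{-2s}\Gamma(\tfrac12+s+it)\Gamma(\tfrac12+s-it)\cosh\pi t.$$
Fix a small $\delta>0$, put $Z=T^{1+\delta}$, and let
$$U_-(l)=\frac1{2\pi i}\int_{(2)}(l/Z)^{-s}e^{s^2}\frac{ds}s,\qquad U_+(l,t)=\frac1{2\pi i}\int_{(2)}(lZ)^{-s}e^{s^2}\gamma_0(s,t)\frac{ds}s.$$
We have $\mathcal L_j=\epsilon_jR_jL(\frac12,u_j)$ for both parities. The usual contour shift therefore gives, for $t_j\asymp T$ and with negligible error,
$$\mathcal L_j=R_j\sum_l\frac{\lambda_j(l)U_+(l,t_j)+\lambda_j(-l)U_-(l)}{\sqrt l}.\tag{3.1}$$
The same holds for $\mathcal L(t)$ with $\eta_t$ in place of $\lambda_j$, since the polar terms are negligible.

For $|t|\asymp T$, all these integrals may be truncated at $|\Im s|\le T^\varepsilon$. There Stirling's formula bounds the quotient in $V_k$ by $O(T^{3\Re s})$, and $\gamma_0$ by $O(T^{2\Re s})$. Each application of $t\partial_t$ costs a factor $O(1+|s|)$. Also $\gamma_0(0,t)=1$ and $\gamma_2(\frac12,t)/\gamma_1(\frac12,t)=1+O(1/T)$. Thus $V_k$ restricts to $m^2n\le T^{3+\varepsilon}$, and $U_\pm$ to $l\le T^{1\mp\delta+\varepsilon}$.

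Our theorems follow from two propositions.

**Proposition 3.1.** *For a weight $h$ of size $T$,*
$$\sum_j\omega_jh(t_j)\mathcal L_j+\int\frac{h(t)\mathcal L(t)}{|\zeta(1+2it)|^2}dt=\frac{12}{\pi^3}L(1,f)L(1,\tilde f)\int h(t)|t|\,dt+O(T^{1+\varepsilon}).$$

**Proposition 3.2.** *Let $t_1,\dots,t_R\asymp T$ be any positive real numbers at mutual distance at least $1$, and put $\Sigma=\sum_r|L(\frac12+it_r,f)|^2$.*

1) *We have $\Sigma\ll T^{6/5+\varepsilon}R^{3/5}$.*

2) *Let $T^{1/6}\le X\le T^{1/4}$, and suppose that no interval of length $T/X$ contains more than $R_0$ of the points. Then*
$$\Sigma\ll T^\varepsilon\Big(T^2X^{-3}+\min\big(T^{1/2}X^{7/2},\ T^{1/4}X^{23/6}R_0^{1/3}\big)\Big).$$

Theorem 1.2 follows from Proposition 3.1 by a dyadic partition of $e^{-t^2/T^2}$. Since $|L(\frac12-it,f)|=|L(\frac12+it,\tilde f)|$, Theorem 1.1 then follows from Theorem 1.3 for $f$ and $\tilde f$.

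**Proof of Theorem 1.3.** Part 2) with $X=T^{3/13}$ gives $\Sigma\ll T^{17/13+\varepsilon}$ for every set of points. This yields the exponent $\frac{17}{13}+2\mu$.

For the exponent $\frac{14}9$, take the maximum of the integrand on each unit interval of $[T,2T]$, and sort these points by the size of $\zeta$. It is enough to prove $V^2\Sigma\ll T^{14/9+\varepsilon}$ when $V\ge1$ and $V\le1+|\zeta(\frac12+it_r)|\le2V$ for all $r$.

Iwaniec [Iw] proved that the fourth moment of $\zeta$ over an interval of length $H\ge T^{2/3}$ at height $T$ is $O(HT^\varepsilon)$. So we may take
$$R_0\ll T^{1+\varepsilon}X^{-1}V^{-4}.\tag{3.2}$$
Heath-Brown's large value estimate [HB], in the form [Iv, Theorem 8.2] with the exponent pair $(\frac29,\frac{11}{18})$, states that
$$R\ll T^\varepsilon(TV^{-6}+T^{15/4}V^{-24}).\tag{3.3}$$
There are three ranges.

I) $V\le T^{49/324}$. Use (3.2) and part 2) with $X=T^{17/78}V^{8/39}$. This gives $V^2\Sigma\ll T^{35/26+\varepsilon}V^{18/13}\le T^{14/9+\varepsilon}$.

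II) $T^{49/324}\le V\le T^{11/72}$. By (3.3), $R\ll T^{1/8}$. Part 2) with $X=T^{1/4}$ and $R_0=R$ gives $V^2\Sigma\ll V^2T^{5/4+\varepsilon}\le T^{14/9+\varepsilon}$.

III) $V\ge T^{11/72}$. Now $R\ll T^{1+\varepsilon}V^{-6}$, and part 1) gives $V^2\Sigma\ll T^{9/5+\varepsilon}V^{-8/5}\le T^{14/9+\varepsilon}$. $\Box$

Sections 4 and 5 prove Proposition 3.1. Sections 6–8 prove Proposition 3.2.

## 4. The diagonal terms

Insert (3.1) into the left side of Proposition 3.1. In the terms with $U_+$ we have $nl\le T^{4-\delta/2}$, so only $n=l$ contributes, by Lemma 2.1. By (2.2),
$$\sum_{m,n}\frac{A(m,n)}{mn}V_1(m^2n,t)U_+(n,t)=\frac1{(2\pi i)^2}\iint\frac{L(1+2s_1,\tilde f)L(1+s_1+s,f)}{\zeta(2+3s_1+s)}\frac{\gamma_1(\frac12+s_1,t)}{\gamma_1(\frac12,t)}\frac{\gamma_0(s,t)}{Z^s}e^{s_1^2+s^2}\frac{ds_1\,ds}{s_1s}.$$
Take $\Re s=\varepsilon$ and move $s_1$ to $\Re s_1=-\frac13$. In the residue at $s_1=0$, move $s$ to $\Re s=-1+\varepsilon$. The argument of $\zeta$ stays to the right of $1$, and we obtain
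$$L(1,f)L(1,\tilde f)/\zeta(2)+O(T^{-1+\delta+\varepsilon}).$$
The sum with $V_2$ gives the same. Integration against $\pi^{-1}h(t)|t|$ produces the main term of Proposition 3.1, with an error $O(T^{1+\delta+\varepsilon})$.

## 5. Sums of Kloosterman sums

To the terms with $U_-$ we apply the second formula of Lemma 2.1. We treat $V_1$; for $V_2$, replace $f$ by $\tilde f$. Restrict dyadically to $m^2n\asymp N_1\le T^{3+\delta}$ and $l\asymp N_2\le T^{1+2\delta}$, and put $C=\sqrt{N_1N_2}/T$. After separating the variables by Mellin inversion, we have to bound
$$\mathcal S=C^{-2}\sum_{m,n,l,c}mA(m,n)S(n,-l;c)\psi_1\Big(\frac{m^2n}{N_1}\Big)\psi_2\Big(\frac l{N_2}\Big)\psi_3\Big(\frac{mc}C\Big)$$
with $\psi_i\in C_c^\infty(0,\infty)$. Poisson summation gives
$$\sum_lS(n,-l;c)\psi_2(l/N_2)=N_2\sum_{d\in\mathbb Z,\ (d,c)=1}e(n\bar d/c)\hat\psi_2(N_2d/c).$$

The term $d=0$ occurs only for $c=1$. It is $N_2/C$ times a smooth sum of $A(m,n)$ with $m\asymp C$. Mellin inversion in (2.2) on the lines $\Re s_1=1+\varepsilon$, $\Re s_2=0$ bounds this sum by $C^{1+\varepsilon}$. So the contribution is $O(N_2T^\varepsilon)$.

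For $d\ne0$ apply (2.3), and put $r=md$, $q=mc$. As $(d,c)=1$, each pair $r\ne0$, $q\ge1$ arises exactly once. Writing $q=n_1k$, we get
$$\frac{N_2}{C^2}\sum_\pm\sum_{r\ne0}\sum_{n_1,n_2}\frac{A(n_2,n_1)}{n_2}\sum_kk\,S(r,\pm n_2;k)\hat\psi_2\Big(\frac{N_2r}{n_1k}\Big)\Psi^\pm\Big(\frac{N_1n_2}{n_1k^3}\Big)\psi_3\Big(\frac{n_1k}C\Big).$$
We may assume $|r|\le T^\delta C/N_2$ and $n_1^2n_2\le T^\delta C^3/N_1$. Then
$$|r|n_1^2n_2\le T^{2\delta-4}N_1N_2\le T^{5\delta}.$$
By (2.1) the $k$-sum is $\ll C^2T^{O(\delta)}$. Hence $\mathcal S\ll T^{1+O(\delta)}$. Since $\delta$ is arbitrary, Proposition 3.1 follows. $\Box$

## 6. A Poincaré series on $GL(3)$

By the approximate functional equation [IK, Theorem 5.3] and Mellin inversion, it suffices to prove Proposition 3.2 with $L(\frac12+it,f)$ replaced by
$$S_N(t)=\sum_nA(1,n)n^{-1/2-it}\psi(n/N),\qquad N\le T^{3/2+\varepsilon},$$
for a fixed $\psi\in C_c^\infty(0,\infty)$. From now on $\Sigma=\sum_r|S_N(t_r)|^2$. The mean value theorem for Dirichlet polynomials gives
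$$\Sigma\ll T^\varepsilon(T+N).\tag{6.1}$$
So we assume $N\ge T$. Let $1\le Y\le X\le T^{3/10}$ be parameters.

### The test vector

For a Whittaker function $W$, let $\Phi(\tau,\xi,\nu)$ be its value at $\left(\begin{smallmatrix}\tau&0\\\nu&\xi\end{smallmatrix}\right)\in GL(2,\mathbb R)$. Call the vector *localized* if $\Phi$ is supported in $\tau,\xi>0$ and
$$\Phi=\Psi\big(X\log(\tau/\xi^2),\ Y\log\tau,\ X^3\nu\big),$$
with $\Psi$ in a bounded subset of $C_c^\infty(\mathbb R^3)$. By (2.5), localized vectors satisfy
$$\|\phi\|^2\ll X^{-4}Y^{-1}.\tag{6.2}$$
Let the elementary matrices $E_{ij}$ act by right differentiation.

**Lemma 6.1.** *The operators $X^{-2}(E_{21}+E_{32})$, $X^{-3}E_{21}$ and $X^{-3}Y^{-1}E_{31}$ send localized vectors to localized vectors.*

**Proof.** Let $L_{ij}W(g)=\frac d{ds}W(\exp(sE_{ij})g)|_{s=0}$. Then $L_{12}W=L_{23}W=2\pi iW$, $L_{13}W=0$ and $L_{11}+L_{22}+L_{33}=0$. On $\Phi$ we have
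$$L_{11}=\tau\partial_\tau,\qquad L_{22}=\xi\partial_\xi+\nu\partial_\nu,\qquad L_{21}=\tau\partial_\nu.$$
The symmetrizations of $\sum_{i<j}(x_{ii}x_{jj}-x_{ij}x_{ji})$ and of $\det(x_{ij})$ act on $W$ by scalars. Order their monomials so that the upper triangular factors act first and the diagonal ones last. The commutators so created have weight zero and lower degree. We obtain
$$L_{32}W=-L_{21}W+P_2W,\qquad 2\pi iL_{31}W=(L_{33}-L_{11}+c)L_{21}W+P_3W.$$
Here $c$ is a constant, and $P_k$ is a fixed polynomial of degree at most $k$ in $L_{11},L_{22}$.

Say that an operator has size $B$ if, after division by $B$, it preserves the above class of functions $\Phi$. Then $L_{11},L_{22}$ have size $X$, and $L_{21}$ has size $X^3$. The operator $L_{11}-L_{33}=2\tau\partial_\tau+\xi\partial_\xi+\nu\partial_\nu$ kills $\tau/\xi^2$, so it has size $Y$. Hence $L_{31}$ has size $X^3Y$.

Conjugating by $\left(\begin{smallmatrix}\tau&0\\\nu&\xi\end{smallmatrix}\right)$ gives $E_{21}=\xi\partial_\nu$, $E_{31}=\tau^{-1}L_{31}$ and $E_{32}=\xi^{-1}L_{32}-\nu(\tau\xi)^{-1}L_{31}$. Therefore
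$$E_{21}+E_{32}=(\xi-\tau/\xi)\partial_\nu+\xi^{-1}P_2-\nu(\tau\xi)^{-1}L_{31}.$$
Multiplication by $\xi-\tau/\xi$ has size $X^{-1}$, so the last operator has size $X^2$. $\Box$

Fix a smooth $w\ge0$, supported in $[-1,1]$ and equal to $1$ near $0$. Let $\phi$ be the localized vector with $\Psi(x_1,x_2,x_3)=w(x_1)w(x_2)w(x_3)$.

### The Fourier–Jacobi coefficient

Put
$$\phi^\flat(g)=\int_0^1\phi(u(0,0,z)g)e(-z)dz.$$
For $J=(J_1,J_2)$ let $a_J\in G$ be the class of $\mathrm{diag}((J_1J_2)^{-1},J_2^{-1},1)$, and let $d^\times J=dJ_1dJ_2/(J_1J_2)$. In (2.4), only $m=1$ and $\gamma=\left(\begin{smallmatrix}0&-1\\1&j\end{smallmatrix}\right)$ contribute to $\phi^\flat$. Multiplying out the matrices, we find
$$\phi^\flat(u(\alpha,\beta,0)a_J)=\sum_{j\in\mathbb Z}e(j\beta)\mathcal A_J(j+\alpha),$$
$$\mathcal A_J(y)=\sum_{n\ge1}\frac{A(1,n)}ne\Big(-\frac ny\Big)\Phi\Big(\frac n{yJ_1J_2},\frac y{J_2},\frac1{J_1J_2}\Big).$$

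Let $\theta_r=t_r/2\pi$, and fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-2,2]$. For $\sum|b_r|^2=1$ put $\varphi_J=\sum_rb_r\varphi_{r,J}$, where
$$\varphi_{r,J}(y)=y^{-1/2-it_r}\psi\Big(\frac{\theta_ry}N\Big)\chi\Big(X\log\frac{\theta_rJ_2}{y^2J_1}\Big)\chi\Big(Y\log\frac{\theta_r}{J_1J_2}\Big)\qquad(y>0).\tag{6.3}$$
On the support of this function,
$$y\asymp J_2\asymp N/T,\qquad J_1\asymp T^2/N.\tag{6.4}$$
In estimates we let $J_1,J_2$ stand for these orders of magnitude. With $\mathcal Z\varphi(\alpha,\beta)=\sum_j\varphi(j+\alpha)e(-j\beta)$, set
$$\mathcal I=\iint\mathcal A_J(y)\varphi_J(y)\,dy\,d^\times J=\int\!\!\int_{[0,1]^2}\phi^\flat(u(\alpha,\beta,0)a_J)\,\mathcal Z\varphi_J(\alpha,\beta)\,d\alpha\,d\beta\,d^\times J.$$

In the first expression substitute $y=n\sigma/\theta_r$, and integrate over $J$ first. The result is a function $\Xi(\sigma)$ supported in $\log\sigma\ll1/X$, with $\Xi^{(i)}\ll X^{i-1}Y^{-1}$. It equals $c_0/(XY)$ for $|\log\sigma|\le1/X$, where $c_0>0$ is a constant. The remaining integral is
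$$\Big(\frac n{\theta_r}\Big)^{1/2-it_r}\int e^{-it_r(1/\sigma+\log\sigma)}\sigma^{-1/2}\psi(n\sigma/N)\Xi(\sigma)d\sigma.$$
Stationary phase at $\sigma=1$, where $\Xi$ is locally constant, gives
$$\mathcal I=\frac{c_0}{XY}\sum_r\frac{b_r\epsilon_r}{\theta_r}\big(S_N(t_r)+O(N^{1/2}T^{-1})\big),\qquad|\epsilon_r|=1.$$
For a suitable choice of the $b_r$ we therefore have
$$\Sigma\ll(TXY)^2|\mathcal I|^2+R.\tag{6.5}$$

For a function $m(\alpha,\beta,J)\ge0$ write
$$\langle m\rangle=XY\int\!\!\int_{[0,1]^2}|\mathcal Z\varphi_J(\alpha,\beta)|^2m\,d\alpha\,d\beta\,d^\times J.$$
By (6.3),
$$XY\int|\varphi_J(y)|^2d^\times J=\sum_{r,r'}b_r\overline{b_{r'}}\,\Xi_{r,r'}\,y^{-1-i(t_r-t_{r'})}\psi(\theta_ry/N)\overline{\psi(\theta_{r'}y/N)}.\tag{6.6}$$
Here $\Xi_{r,r'}\ll1$ does not depend on $y$, and it vanishes unless $t_r-t_{r'}\ll T/X$. Integrating over $y$ shows that $\langle1\rangle\ll1$.

### Reduction to counting

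Let $\mathcal B$ be the set of lower unipotent matrices $v$ with
$$|v_{32}|\le X^{-2},\qquad|v_{21}-v_{32}|\le X^{-3},\qquad|v_{31}|\le3X^{-3}Y^{-1}.$$
Its volume is $\asymp X^{-8}Y^{-1}$. Since $Y\le X$, the elements of $\mathcal B\mathcal B^{-1}$ satisfy the same inequalities up to constants.

Apply $|q(0)|\le\int_0^1(|q|+|q'|)$ successively along the three flows of Lemma 6.1. This gives
$$|\phi^\flat(g)|\ll X^8Y\sum_{\phi_1}\int_{\mathcal B}|\phi_1^\flat(gv)|dv,$$
where $\phi_1$ runs over eight localized vectors.

Define $\mathsf F(u(\alpha,\beta,z)a_Jv)=|\mathcal Z\varphi_J(\alpha,\beta)|$ for $v\in\mathcal B$, and $\mathsf F=0$ elsewhere. Its support lies in the set $\Omega$ of all $ua_Jv$ with $u\in U$, $J$ as in (6.4), and $v\in\mathcal B$. Haar measure on $\Omega$ is $(J_1J_2)^2du\,d^\times J\,dv$. So for one of the $\phi_1$,
$$|\mathcal I|\ll\frac{X^8Y}{T^2}\int_{U(\mathbb Z)\backslash G}|\phi_1^\flat|\mathsf F=\frac{X^8Y}{T^2}\int_{\Gamma\backslash G}\phi_1P,\qquad P(g)=\sum_{\gamma\in U(\mathbb Z)\backslash\Gamma}F(\gamma g).$$
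Here $F=\mathsf F\,\overline{\mathrm{sgn}\,\phi_1^\flat}$, so that $F(u(0,0,z)g)=e(-z)F(g)$. By Cauchy's inequality, (6.2) and (6.5),
$$\Sigma\ll X^5Y\mathcal M+R,\qquad\mathcal M=\frac{X^9Y^2}{T^2}\int_{U(\mathbb Z)\backslash G}\ \sum_{\gamma\in U(\mathbb Z)\backslash\Gamma}F(\gamma g)\overline{F(g)}\,dg.\tag{6.7}$$

The coset of $\gamma$ is determined by its last row $\mathbf c=(c_1,c_2,c_3)$ and the first column $\mathbf d=(d_1,d_2,d_3)^t$ of $\gamma^{-1}$. These vectors are primitive and $\mathbf c\mathbf d=0$. Inversion of $\gamma$ exchanges $c_1$ and $d_3$.

For $u=u(\alpha,\beta,z)$ write $\mathbf cu=(c_1,C_2,C_3)$ and $u^{-1}\mathbf d=(D_1,D_2,d_3)^t$. Thus
$$C_2=c_1\alpha+c_2,\quad C_3=c_1z+c_2\beta+c_3,\quad D_2=d_2-\beta d_3,\quad D_1=d_1-\alpha d_2+(\alpha\beta-z)d_3.$$
Put
$$s_1=\frac{C_2}{J_2C_3},\qquad s_2=-\frac{D_2}{J_1D_1},\qquad\rho_1=\frac{c_1}{J_1J_2C_3},\qquad\rho_2=\frac{d_3}{J_1J_2D_1}.$$
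The relation $\mathbf c\mathbf d=0$ becomes
$$\rho_1+\rho_2=s_1s_2.\tag{6.8}$$

Suppose that $g=ua_Jv$ and $\gamma g=u'a_{J'}v'$ both lie in $\Omega$. Then $\gamma ua_J=u'a_{J'}v''$ with $v''\in\mathcal B\mathcal B^{-1}$. Compare the last rows, and also the first columns of the inverses. This gives $v''_{32}=s_1$, $v''_{21}=s_2$, $v''_{31}=\rho_1$ and $C_3D_1=J_1'J_2'/(J_1J_2)$, and hence
$$0<C_3,D_1\asymp1,\qquad s_1,s_2\ll X^{-2},\qquad s_1-s_2\ll X^{-3},\qquad c_1,d_3\ll K:=\frac T{X^3Y}.\tag{6.9}$$
Call $\gamma$ *admissible* at $(u,J)$ if (6.9) holds.

Consider any union of double cosets of $U(\mathbb Z)$ that is stable under inversion. Since $2|F(\gamma g)F(g)|\le|F(\gamma g)|^2+|F(g)|^2$, its contribution to $\mathcal M$ is
$$\ll\langle m\rangle,\qquad m(\alpha,\beta,J)=\int_0^1\#\{\text{admissible cosets in the union}\}\,dz.\tag{6.10}$$

## 7. Counting matrices: Part I

Here we prove part 1) of Proposition 3.2. Take
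$$Y=X=(RT^2)^{1/10}T^\varepsilon.$$
By (6.1) we may assume $N\ge X^6$. Then $X^5\ge T^{1+\varepsilon}$, $X\ll J_2=o(X^3)$ and $X^2\ll J_1T^{\varepsilon}$. By (6.7) it suffices to prove
$$\mathcal M\ll1+RT^{2+\varepsilon}X^{-10}.\tag{7.1}$$
The identity coset contributes $O(1)$.

**Exactly one of $c_1,d_3$ is zero.** Suppose $c_1=0\ne d_3$. Then $(d_2,d_3)=k(c_3,-c_2)$ with $kc_2\ne0$, and
$$s_1=\frac{c_2}{J_2C_3},\qquad s_2=-\frac{kC_3}{J_1D_1}.$$
We have $c_2\ll J_2X^{-2}$, and for each $c_2$ there are $O(1)$ values of $c_3$. Moreover $s_2/s_1=1+O(J_2X^{-3}/|c_2|)$. So $|k|\asymp|c_2|J_1/J_2$, and $D_1$ lies in an interval of length $O(J_2X^{-3}/|c_2|)$ that does not depend on $z$. The sum over $d_1$ and the integral over $z$ give the length of this interval. Thus
$$m\ll J_2X^{-2}\cdot J_1X^{-3}\ll1.$$
If $d_3=0\ne c_1$, then $(c_1,c_2)=k(-d_2,d_1)$ and $C_2=kD_1$. The same count applies, with $k,d_2,C_3$ in the roles of $c_2,k,D_1$. By (6.10) these terms contribute $O(1)$.

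For all other $\gamma$ we use $\mathsf F\le\sum_r|b_r|\mathsf F_r$, where $\mathsf F_r$ is formed from $\varphi_{r,J}$, and apply the argument for (6.10) to each pair $r,r'$. The last factor of (6.3) confines $J$ to a set of measure $O(1/X)$. It also gives the extra condition
$$C_3D_1=t_{r'}/t_r+O(1/X).\tag{7.2}$$
Let $m$ now count the remaining admissible cosets that satisfy (7.2). Then (7.1) will follow from
$$\int_{[0,1]^2}|\mathcal Z\varphi_{r,J}|^2m\,d\alpha\,d\beta\ll T^{2+\varepsilon}X^{-11}\tag{7.3}$$
for fixed $r,r',J$. Note that $\varphi_{r,J}$ vanishes unless $\theta_r=J_1J_2(1+O(1/X))$ and $y=J_2(1+O(1/X))$.

**The case $c_1=d_3=0$.** Here $c_2d_2=0$. If $d_2=0$, then $c_2\ll J_2X^{-3}$, so $c_2=0$ and we have the identity coset. Hence $\mathbf c=(0,0,1)$ and $0\ne d_2\ll J_1X^{-3}$.

For each $d_2$, condition (7.2) holds for a set of $\alpha$ of measure $O(1/X)$. For each $\alpha$, Parseval's identity gives $\int_0^1|\mathcal Z\varphi_{r,J}|^2d\beta\ll1/X$. The contribution to (7.3) is $\ll J_1X^{-5}\ll T^2X^{-11}$.

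**The case $c_1d_3\ne0$.** We first need a majorant.

**Lemma 7.1.** *For each $\alpha_0$ there is a function $G_0$ of period $1$, with $\int_0^1G_0\ll1/X$, such that*
$$|\mathcal Z\varphi_{r,J}(\alpha_0+\delta,\beta)|^2\le G_0(\sigma),\qquad\sigma=\beta-\delta J_1/J_2,$$
*for $0\le\delta\le X^2/J_1$.*

**Proof.** The left side is $|\sum_jB_j(\delta)e(-j\sigma)|^2$, where, with $y=j+\alpha_0$,
$$B_j(\delta)=\varphi_{r,J}(y+\delta)\,e\big(\theta_r\log(J_2+\delta)-(y-J_2)\delta J_1/J_2\big).$$
There are $O(J_2/X)$ terms, each $O(J_2^{-1/2})$. The phase of $B_j$ has derivative
$$(y-J_2)\Big(\frac{\theta_r}{(y+\delta)(J_2+\delta)}-\frac{J_1}{J_2}\Big)\ll\frac{J_1}{X^2}.$$
Differentiating the amplitude costs $X/J_2\ll J_1/X^2$. So $B_j'\ll J_2^{-1/2}J_1/X^2$. Take for $G_0$ the supremum over $\delta$, and apply Sobolev's inequality in $\delta$ and Parseval's identity in $\sigma$. $\Box$

Fix $c_1,d_3$. The group $U(\mathbb Z)$ acts freely on the right on the corresponding cosets. An orbit is specified by $c_2\bmod c_1$, by $d_2\bmod d_3$, and by one of at most $(c_1,d_3)$ classes $c_3\bmod c_1$. For each orbit we unfold the integral over $(\alpha,\beta,z)$ to $\mathbb R^3$.

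By (6.9), $\alpha+c_2/c_1\ll J_2/(X^2|c_1|)$. This range is covered by $O(K/|c_1|)$ intervals of the kind in Lemma 7.1. On each of them,
$$\sigma-d_2/d_3\ll J_1/(X^2|d_3|).\tag{7.4}$$

We change variables to $(s_1-s_2,\ \log(C_3D_1),\ \sigma)$. Differentiate $(s_1-s_2,\log(C_3D_1),J_2\sigma)$ along the left invariant fields $E_{12}/J_1$, $E_{23}/J_2$, $E_{13}/(J_1J_2)$ on $U$. The results are the rows of
$$\begin{pmatrix}\rho_1+s_2^2&s_2&-1\\-\rho_2-s_1^2&s_1&1\\-s_1\rho_1-s_2\rho_2&\rho_1-\rho_2&0\end{pmatrix}.$$
By (6.8) and (6.9), the determinant is, up to sign,
$$(\rho_1-\rho_2)^2+(s_1+s_2)(s_2\rho_1+s_1\rho_2)=(\rho_1-\rho_2)^2+2(\rho_1+\rho_2)^2+O\big(X^{-5}(|\rho_1|+|\rho_2|)\big).$$
Since $|\rho_i|\gg1/T$ and $X^5\ge T^{1+\varepsilon}$, this is $\asymp(c_1^2+d_3^2)/T^2$. Hence the Jacobian of our change of variables is $\asymp(c_1^2+d_3^2)/J_2$. Each point has $O(1)$ admissible preimages, since they are isolated solutions of polynomial equations of bounded degree.

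The first two new variables range over intervals of lengths $O(X^{-3})$ and $O(X^{-1})$. The integral of $G_0$ over (7.4), summed over $d_2\bmod d_3$, is $\ll(1+J_1X^{-2})/X\ll T^\varepsilon J_1X^{-3}$. So the pair $c_1,d_3$ contributes
$$\ll(c_1,d_3)\cdot|c_1|\cdot\frac K{|c_1|}\cdot\frac{J_2}{c_1^2+d_3^2}\cdot X^{-4}\cdot\frac{T^\varepsilon J_1}{X^3}\ll\frac{T^{2+\varepsilon}}{X^{11}}\,\frac{(c_1,d_3)}{c_1^2+d_3^2}.$$
Summing over $c_1,d_3\ll K$ costs $O(\log^2T)$. This proves (7.3), and with it part 1). $\Box$

## 8. Counting matrices: Part II

For part 2) take $Y=1$, so that $K=T/X^3$. By (6.1) we may assume $N\ge T^2X^{-3}$, so that $J_1\ll X^3$. Put
$$\mathcal C(Q)=1+\big(R_0^2T/(XQ^2)\big)^{1/3}.$$
We shall prove
$$\mathcal M\ll T^\varepsilon\Big(K^3X/T+\min\big(K,\ KXT^{-1/2}\mathcal C(T^{1/2})\big)^{1/2}\Big).\tag{8.1}$$
This gives part 2) by (6.7), since $T^{1/4}X^4\le T^2X^{-3}$.

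Admissible matrices are unusually numerous near rational points $(\alpha,\beta)$ of small denominator. Two lemmas deal with this.

**Lemma 8.1.** *For an integer $q\ge1$ and $\delta>0$,*
$$\big\langle\#\{a:|\alpha-a/q|\le\delta\}\big\rangle\ll T^\varepsilon q\delta\,\mathcal C(qJ_2),\qquad\big\langle\#\{a:|\beta-a/q|\le\delta\}\big\rangle\ll T^\varepsilon q\delta\,\mathcal C(qJ_1).$$

**Proof.** Put $Q=qJ_2$ and $H=T/X$. By Parseval's identity in $\beta$, the first bound follows if
$$\frac Xq\sum_{y\in\eta+\mathbb Z/q}\int|\varphi_J(y)|^2d^\times J\ll T^\varepsilon\mathcal C(Q)\tag{8.2}$$
uniformly in $\eta$. Insert (6.6). By the first and second derivative tests for exponential sums, the coefficient of $b_r\overline{b_{r'}}$ is
$$\ll(1+|t_r-t_{r'}|)^{-1}+|t_r-t_{r'}|^{1/2}/Q.$$

We now use Huxley's subdivision [Hu]. Let $n\ge1$. Split the points in each of the consecutive intervals of length $H$ into $O(n)$ groups, of diameter at most $H/n$ and with at most $1+R_0/n$ members. Colour the groups with $O(n)$ colours, so that $\Xi_{r,r'}=0$ for points in different groups of the same colour. By Cauchy's inequality over the colours, the left side of (8.2) is
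$$\ll n\big(\log T+R_0H^{1/2}n^{-3/2}Q^{-1}\big).$$
The choice $n\asymp\mathcal C(Q)$ proves (8.2).

For the second bound we use $\int_0^1|\mathcal Z\varphi_J|^2d\alpha=\sum_k|\hat\varphi_J(k+\beta)|^2$. By stationary phase, the leading term of $\hat\varphi_{r,J}(-y)$ is a unimodular constant times
$$y^{-1/2+it_r}\psi\Big(\frac{\theta_r^2}{Ny}\Big)\chi\Big(-X\log\frac{\theta_rJ_1}{y^2J_2}\Big)\chi\Big(\log\frac{\theta_r}{J_1J_2}\Big).$$
The expansion proceeds in powers of $X^2/T$. Its further terms have the same form, with other fixed functions in place of $\psi,\chi$, and the remainder is negligible and decays rapidly in $y$. This is the shape (6.3) with $J_1,J_2$ exchanged, so the same proof applies. $\Box$

For $c_1d_3\ne0$, let $\ell(\gamma)$ be the product of the primes that divide $c_2$ and exactly divide $(c_1,d_3)$. Otherwise let $\ell(\gamma)=1$. The matrices with $p\mid(c_1,c_2)$ form a group. So $\ell(\gamma)$ depends only on the double coset, and $\ell(\gamma^{-1})=\ell(\gamma)$.

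**Lemma 8.2.** *We have $\mathcal M\ll T^\varepsilon\langle m\rangle$, where now*
$$m=\int_0^1\sum_{\gamma\ \mathrm{admissible}}\ell(\gamma)^{-1/2}\,dz.$$

**Proof.** For $c_1d_3=0$ use (6.10). A double coset with $c_1d_3\ne0$ contributes $I(\gamma)=\int_GF(\gamma g)\overline{F(g)}dg$ to the integral in (6.7).

Let $\ell=\ell(\gamma)$, and put $u_{\mathbf x}=u(0,x_2/\ell,x_1/\ell)$ for $\mathbf x\in\mathbb Z^2$. Group together the double cosets of the integral matrices $u_{\mathbf x'}\gamma u_{\mathbf x}^{-1}$, with $\mathbf x,\mathbf x'\bmod\ell$. They are distinct and have the same $\ell$. This defines a partition, because $U(\mathbb Z)$ normalizes the group of all $u_{\mathbf x}$.

If $M$ is the upper left $2\times2$ block of $\gamma$, the condition for integrality is
$$M\mathbf x\equiv k\mathbf x'\pmod\ell,\qquad k=c_3-(c_1x_1+c_2x_2)/\ell.\tag{8.3}$$
The sum of $I$ over the group is the integral over $g$ of the bilinear form
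$$\sum_{(8.3)}e\Big(\frac{x_1-x_1'}\ell\Big)F(u_{(0,x_2')}\gamma g)\overline{F(u_{(0,x_2)}g)}.$$
Its matrix, indexed by $x_2'$ and $x_2$, is a tensor product over the primes $p\mid\ell$. We claim that each factor has norm at most $2\sqrt p$, and that each index which occurs in it does so for at least $p-1$ solutions.

Replacing $\gamma$ by $\gamma^{-1}$ if necessary, assume $p\nmid c_1/\ell$. Both $M$ and $c_3$ are invertible modulo $p$, so (8.3) forces $k\not\equiv0$. The solutions are therefore parametrized by $(k,x_2)\in\mathbb F_p^\times\times\mathbb F_p$, and
$$x_i'=\text{const}+\Lambda_i(x_2)/k\qquad(i=1,2)$$
with linearly independent affine functions $\Lambda_1,\Lambda_2$. Apart from a function of $x_2$, the phase is a nontrivial additive character evaluated at $ak-\Lambda_1(x_2)/k$, for some $a\ne0$.

If $\Lambda_2$ is constant, then up to unimodular row and column factors we get part of the Fourier matrix of $\mathbb F_p$. Its norm is at most $\sqrt p$.

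Otherwise take $x=\Lambda_2(x_2)$ as a variable. After absorbing unimodular factors, the form becomes
$$\sum_{x\in\mathbb F_p}\sum_{k\ne0}F_1(x/k)F_2(x)\,e\big((a'k+b'\bar k)/p\big),\qquad a'b'\ne0.$$
This is diagonalized by the multiplicative characters and the point mass at $0$; a similar step occurs in [DLY]. The eigenvalues are twisted Kloosterman sums, which Weil's bound estimates by $2\sqrt p$. In both cases the assertion about the indices is clear, and the claim follows.

The bilinear form is therefore
$$\ll\ell^{-1/2+\varepsilon}\sum_{(8.3)}\big(|F(u_{\mathbf x'}\gamma g)|^2+|F(u_{\mathbf x}g)|^2\big),$$
and it vanishes unless $g,\gamma g\in\Omega$. Sum over the groups and use the symmetry $\gamma\mapsto\gamma^{-1}$. $\Box$

It remains to estimate $m$. We first show that **at a given $(u,J)$, each $\mathbf c$ has $O(1)$ admissible partners $\mathbf d$.** Two different partners $\mathbf d,\mathbf d'$ are not proportional, so $\mathbf d\times\mathbf d'$ is a nonzero integer multiple of $\mathbf c$. Hence $|D_1D_2'-D_2D_1'|\ge C_3$, that is, $|s_2-s_2'|\gg1/J_1\gg X^{-3}$. On the other hand $s_2=s_1+O(X^{-3})$.

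**Small $c_1$.** Let $B_0$ be a large constant. The number of admissible $\mathbf c$ with $|c_1|\le B_0TX^{-4}$ is
$$\ll TX^{-4}(1+J_2X^{-2})\ll T^{3/2+\varepsilon}X^{-6}\le T^\varepsilon K^3X/T.$$
This is acceptable in (8.1).

**Large $c_1$.** If $|c_1|>B_0TX^{-4}$, then (6.8) gives $|d_3|\asymp|c_1|$. Write
$$(c_1,c_2)=k(q_1,-a_1),\qquad(d_3,d_2)=l(q_2,a_2),$$
where the fractions $a_i/q_i$ are reduced and $q_i\ge1$. Split dyadically into ranges $q_i\asymp Q_i$ and $|c_1|\asymp K/\lambda$, where $\lambda\gg1$ and $\lambda Q_i\ll K$. From now on $m$ denotes the contribution of one such range.

We have $J_1(\alpha-a_1/q_1)=s_1/\rho_1$ and $J_2(\beta-a_2/q_2)=s_2/\rho_2$. Also $s_1\rho_2+s_2\rho_1=s_1^2s_2+(s_2-s_1)\rho_1$, by (6.8). Therefore
$$J_1\Big(\alpha-\frac{a_1}{q_1}\Big),\ J_2\Big(\beta-\frac{a_2}{q_2}\Big)\ll\lambda X,\qquad J_1\Big(\alpha-\frac{a_1}{q_1}\Big)+J_2\Big(\beta-\frac{a_2}{q_2}\Big)\ll\lambda^2.\tag{8.4}$$

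Let $n_1(\alpha)$ and $n_2(\beta)$ count the fractions that satisfy the first and the second of these bounds. Put
$$\Theta_i=\lambda XQ_i^2/J_i,\qquad\mathcal C_1=\mathcal C(Q_1J_2),\qquad\mathcal C_2=\mathcal C(Q_2J_1).$$
The spacing of Farey fractions gives $n_i\ll1+\Theta_i$, and Lemma 8.1 gives $\langle n_i\rangle\ll T^\varepsilon\Theta_i\mathcal C_i$. Treating $\Theta_i\ge1$ and $\Theta_i<1$ separately, we find for $0<x\ll K$ that
$$\min(x,x^{1/2})\langle n_i\rangle\ll T^\varepsilon\big(x\Theta_i+\min(K,x\Theta_i\mathcal C_i)^{1/2}\big).\tag{8.5}$$

We also need an elementary estimate. For $q\le T^2$, let $k^*$ be the product of the primes $p\nmid q$ that divide $k$ exactly once. Each prime factor of $k/k^*$ divides $q$ or is repeated. Summing first over $k^*$ gives
$$\sum_{k\le x}(k^*)^{-1/2}\ll T^\varepsilon x^{1/2}\qquad(x\le T).\tag{8.6}$$
There are two cases.

I) $Q_1J_2\le T^{1/2}$. We have $(k,c_3)=1$, so $\mathbf c\mathbf d=0$ implies $k\mid d_3$. Hence $k^*\mid\ell(\gamma)$, with $q=q_1$. Given $a_1/q_1$ and $k$, there are $O(1)$ choices of $c_3$ and of $\mathbf d$. So (8.6) gives
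$$m\ll T^\varepsilon x^{1/2}n_1,\qquad x=K/(\lambda Q_1)\gg1.$$
Here $x\Theta_1\asymp KXQ_1J_2/T$. The function $Q\,\mathcal C(Q)$ is increasing, and $KXT^{-1/2}\le K^3X/T$. Thus (8.5) gives the bound (8.1).

II) $Q_1J_2>T^{1/2}$. Since also $Q_2J_1\gg T^{1/2-\varepsilon}$, both $\mathcal C_i$ are $\ll T^\varepsilon\mathcal C(T^{1/2})$.

Fix the two fractions, and let $d=(c_1,d_3)$. As above $k\mid d$, and likewise $l\mid d$. Moreover $d$ divides $kq_1$, $lq_2$ and $c_2d_2=-kla_1a_2$. As $(q_1,q_2,a_1a_2)=1$, it follows that $d\mid kl$. We can therefore write
$$|k|=he_2,\qquad|l|=he_1,\qquad d=he_1e_2,\qquad e_i\mid q_i.$$
Put $x=K/(\lambda Q_1Q_2)$. There are $O(T^\varepsilon)$ pairs $e_1,e_2$. For each of them $h\asymp h_0$, where $h_0=K/(\lambda Q_1e_2)\gg\max(1,x)$.

Given $k$ and $l$, the equation $\mathbf c\mathbf d=0$ fixes $c_3$ modulo $c_1/d$, and then fixes $d_1$. The integral over $z$ of the number of such $c_3$ with $C_3\asymp1$ is $\ll d/|c_1|\asymp x/h_0$. Also $h^*\mid\ell(\gamma)$, with $q=q_1q_2$. By (8.6), the two fractions contribute to $m$ at most
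$$T^\varepsilon xh_0^{-1/2}\ll T^\varepsilon\min(x,x^{1/2}).$$

By the last bound in (8.4), each $a_1/q_1$ allows $O(1+\lambda^2Q_2^2/J_2)$ fractions $a_2/q_2$. Using $n_1\ll1+\Theta_1$ and $\lambda Q_i\ll K$, we get
$$m\ll T^\varepsilon\Big(\min(x,x^{1/2})\,n_1+\frac{K^2}{Q_1J_2}+\frac{K^3X}T\Big).$$
The same bound holds with the indices $1$ and $2$ exchanged. In both versions the middle term is $\ll K^2T^{-1/2+\varepsilon}\le T^\varepsilon K^3X/T$.

Finally, $(x\Theta_1)(x\Theta_2)\asymp K^2X^2/T$. So $x\Theta_i\ll KXT^{-1/2}$ for one of the two indices, and (8.5) with this index gives (8.1).

This proves Proposition 3.2, and with it Theorems 1.3 and 1.1. $\Box$
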